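# A non-elliptic web basis for $\mathfrak{so}(7)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that non-elliptic diagrams, taken up to two local moves, give a basis of the invariant tensors in any tensor product of fundamental representations of $U_q(B_3)$. The basis is permuted by rotations and reflections. For the spin representation it is defined over $\mathbb Z[q+q^{-1}]$.

*Key words:* invariant tensors, webs, spin representation

## 1. Introduction

In this paper we construct a basis of the invariant tensors of $\mathfrak{so}(7)=B_3$ which is described by the faces of planar diagrams. For the Lie algebras of rank two this was done by Kuperberg [K]. His relations remove the faces of positive curvature, and the remaining *non-elliptic* diagrams form a basis which is permuted by rotation.

Westbury [W] gave a finite presentation of the category of invariant tensors of the spin representation of $U_q(B_3)$. He points out that it is not confluent as a presentation by planar diagrams, and his basis of irreducible words depends on a base point. The centraliser algebras in all ranks were studied by Wenzl [We], and Bodish, Elias and Rose [BER2] gave a presentation over $\mathbb C(q)$ in all ranks. They record in [BER2, §1.2] the open problem of finding non-elliptic, rotation-invariant bases in rank three and higher. The case of $\mathfrak{sl}(4)$ was solved by Gaetz, Pechenik, Pfannerer, Striker and Swanson [GPPSS]; see also Hagemeyer [H].

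Our main result solves this problem for $B_3$, and so strengthens the presentation of [W] to a basis theorem of Kuperberg's kind. We use the trivalent diagrams of [W] and two moves. A diagram is non-elliptic if no sequence of moves produces a face with fewer than six sides, other than a square of spin edges. This form of definition is taken from [GPPSS]. We prove the following.

* The classes of non-elliptic diagrams give a basis over $\mathbb Z[q+q^{-1}]$ (Theorem 6.1).
* Each class has a canonical tensor, and these tensors are permuted by the dihedral group (Theorem 7.3).
* Over $\mathbb Q(q)$ the same holds for every tensor product of fundamental representations (Theorem 8.1).

The arguments are special to rank three, and we do not obtain such a basis for $\mathfrak{so}(2n+1)$ with $n>3$.

In §2 we define the diagrams and the moves, and in §3 we derive the relations. In §4 we show that the non-elliptic diagrams span. In §5 we bound the number of classes by the number of triples of non-crossing Dyck paths, and in §6 we compare the two results. In §7 we construct the canonical tensors, and in §8 we treat the other fundamental representations.

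## 2. Diagrams

A *diagram* is a trivalent graph in a disc with two single edges and one double edge at each vertex. Closed single loops are allowed. There are $2m$ boundary points, all on single edges. The boundary arcs between them are *gaps*, and a face is *interior* if it meets no gap.

Contracting each double edge gives a four-valent graph, whose vertices we call *crossings*. At a crossing, the two opposite corners which lay along the double edge are *wide* and the other two are *narrow*. A diagram is the same thing as a four-valent graph with this choice at each crossing. To *switch* a crossing is to make the other choice.

The *size* $|f|$ of a face is its number of corners, with wide corners counted twice. For an interior face this is its number of sides in the trivalent graph. The words *triangle* and *quadrilateral* refer to interior faces of the four-valent graph. We reserve three further names:

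* a *hexagon* is a triangle with three wide corners;
* a *square* is a quadrilateral with no wide corner;
* a *pentagon* is a quadrilateral with exactly one wide corner.

The *strands* of a four-valent graph go straight through the crossings. A *triangle move* passes one side of a triangle across the opposite crossing. There are two moves on diagrams, and both are reversible.

**Hexagon move.** Apply a triangle move to a hexagon, and make the new triangle a hexagon. This preserves the size of every face.

**Slide.** Suppose a square shares a side with a quadrilateral whose only wide corners are at the ends of this side. Switch these two crossings. The quadrilateral, which we call the *target*, becomes a square.

**Definition 2.1.** The *class* of a diagram is the set of diagrams obtained from it by these moves. A diagram is *non-elliptic* if, throughout its class, every interior face which is a disc is a square or has size at least six.

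A four-valent graph is *lensless* if no strand is closed or crosses itself, and no two strands cross twice. We use the following standard facts, which go back to Steinitz; see [CIM].

**Lemma 2.2.**

(a) If a graph is not lensless, then triangle moves produce an interior face which is an embedded disc with at most two corners.

(b) In a lensless graph let $e$ be an edge or a gap, and suppose the two strands transverse to $e$ at its ends cross. Then triangle moves which do not involve the ends of $e$ turn the region bounded by $e$ and these strands into a face.

(c) A lensless graph has a triangle if and only if three of its strands cross pairwise. Lensless graphs with the same pairing of the boundary points are related by triangle moves.

**Lemma 2.3.** A non-elliptic diagram is lensless. No triangle in it has a crossing in common with a square. Opposite sides of a square lie on disjoint strands.

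*Proof.* Every triangle in the class is a hexagon, so every triangle move can be carried out as a hexagon move. The first statement therefore follows from (a).

A hexagon which meets a square shares a side with it. The hexagon move then turns the square into a triangle of size four, which is not allowed. Finally, if two opposite sides of a square were on strands which cross, then (b) would bring a triangle next to the square. ∎

## 3. Relations

Put $\delta=q+q^{-1}$ and $\{k\}=q^k+q^{-k}$, so that
$$\{2\}=\delta^2-2,\qquad \{3\}=\delta(\delta^2-3),\qquad \{5\}=\delta(\delta^4-5\delta^2+5).$$
Let $S$ be the spin representation and $V$ the vector representation. Then $S\otimes S=\Lambda^0\oplus\Lambda^1\oplus\Lambda^2\oplus\Lambda^3$, where $\Lambda^1=V$ and $\Lambda^2$ is the adjoint representation. Let $I_m$ be the space of invariants in $S^{\otimes 2m}$ over $\mathbb Q(q)$.

We take the following from [W, §§2–5]. There is a pivotal functor which sends the single edge to $S$ and the double edge to $V$. The diagrams span $I_m$, and $\dim I_m$ is the number of triples $P_3\ge P_2\ge P_1$ of Dyck paths of length $2m$. The single and double loops have the values $\delta\{3\}\{5\}$ and $\{5\}[7]/\delta$.

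Let $U$ be the cup and cap on two strands. Let $H$ join the two strands by a double edge, and let $K$ be its quarter turn. Put
$$X=(H+1)/\delta,\qquad X'=(K+U)/\delta .$$
Up to sign conventions these are the elements $\mathsf X^{(1)},\mathsf X^{(2)}$ of [BER1], and the rank two analogue is Kuperberg's four-valent vertex. Their eigenvalues are as follows.

| | $\Lambda^0$ | $\Lambda^1$ | $\Lambda^2$ | $\Lambda^3$ |
|---|---|---|---|---|
| $X$ | $\{2\}\{3\}$ | $-\{3\}$ | $\delta$ | $0$ |
| $X'$ | $\{3\}\{5\}$ | $\delta\{3\}$ | $0$ | $0$ |

The first square relation, the pentagon relation and the hexagon relation of [W] become
$$X^2=\delta X+\{2\}X',\tag{1}$$
$$X_1X_2X_1=-X_1'X_2-X_2X_1'+X_1+\delta X_1',\tag{2}$$
$$X_1X_2'X_1=X_2X_1'X_2.\tag{3}$$

From now on the tensor $\langle D\rangle$ of a diagram is obtained by putting $X$ at each crossing. Thus (3) says that the hexagon move does not change $\langle D\rangle$.

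It is convenient to regard a double edge as carrying $T=V\oplus\Lambda^0$. Let $\omega$ be the double arc of [W] and $\gamma$ its trivalent vertex. Our vertex $x$ has components $\gamma$ and the plain single strand. Two double legs are glued using $\delta^{-1}(\omega\oplus1)$, so the double arc is $A=\delta(\omega\oplus 1)$. Let $\bullet$ be the invariant of $T$ with components $(0,\delta)$. Gluing $\bullet$ to the leg of $x$ erases that leg.

Let $x^k$ be a single strand with $k$ double legs on one side, and let $L_k$ be a single loop with $k$ outward legs. The tensor $Xx^k$ is obtained by joining the two ends of $x^k$ by a double edge. It has one interior face, with one wide corner and $k$ narrow corners.

Let $Q$ be the component of $L_4$ with all four legs in $V$. Define an invariant $Y$ of $T^{\otimes4}$ whose components are
$$-Q/\delta,\qquad \delta^2\omega,\qquad \delta^2(3-2\delta^2)$$
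when four, two or none of the legs are in $V$, and are zero otherwise. It has all the symmetries of the square. Finally put
$$\hat x=x-\delta\bullet,\qquad \hat A=A-\delta\bullet^2,\qquad B=\delta^{-1}(x^2-\hat x^2)=\bullet x+x\bullet-\delta\bullet^2 .$$

**Proposition 3.1.** The following relations hold. Each sum is over the choices of the legs which carry dots.
$$\begin{aligned}
L_0&=\delta\{3\}\{5\},\qquad L_1=\{3\}\{5\}\bullet,\\
L_2&=\delta\{3\}A+\{3\}(\delta^4-5\delta^2+4)\bullet^2,\\
L_3&=\{3\}\textstyle\sum A\bullet+(\delta^2-3)(\delta^4-5\delta^2+2)\bullet^3,\\
L_5&=-\textstyle\sum Y\bullet+\delta\sum A\bullet^3+\delta^2(\delta^2-8)\bullet^5,\\
Xx^0&=\{2\}\{3\}x^0,\qquad Xx=-\{3\}x+(\delta^2-1)(\delta^2-3)\bullet,\\
Xx^2&=\delta x^2+\hat A-\{2\}B,
\end{aligned}\tag{4}$$
$$L_4=-\delta Y+\{2\}\textstyle\sum A\bullet^2+\delta\{2\}(\delta^2-6)\bullet^4,\tag{5}$$
$$Xx^3=Yx+\delta^{-1}(x^3-\hat x^3).\tag{6}$$
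Here $Yx$ is $Y$ with one leg glued to $x$. Gluing a dot to one leg of $Y$ gives $\sum A\bullet-2\delta\bullet^3$.

*Proof.* We compare the components with $j$ legs in $V$. For $L_k$ these are $\delta\{3\}\{5\}$, $\delta^2\{3\}\omega$ and $Q$ when $j=0,2,4$. They vanish for $j=1,3,5$, since $V^{\otimes j}$ then has no invariants.

For $Xx^k$ the components with $j=0,1,2,3$ are
$$\{2\}\{3\},\qquad -\{3\}\gamma,\qquad \delta(\gamma^2+\omega),\qquad -\delta^{-2}Q\gamma .$$
The first two come from the table and the third is the second square relation of [W]. For the fourth, $V^{\otimes3}$ contains neither $\Lambda^0$ nor $\Lambda^2$, and $X=-X'/\delta$ on $\Lambda^1\oplus\Lambda^3$. Substituting these values gives each relation. ∎

All the coefficients lie in $\mathbb Z[\delta]$. Since $x\colon T\to S\otimes S$ is injective, (2) also holds when the third strand is removed and the double edge of $X_2$ is left as a free leg. The terms without $X_2$ then carry a dot.

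Next we consider the slide. Draw a single strand from left to right, with the two free legs of the target pointing down. Draw the square above the strand, with its two free legs pointing up. Let $G$ be this tensor with the square replaced by $Y$. The slide replaces $G$ by its half turn. We use arrows to indicate the upper and lower legs.

**Lemma 3.2.** The tensor $Z=G+B^\uparrow\hat A^\downarrow$ is invariant under the half turn and under the left-right reflection.

*Proof.* Invariance under the reflection is clear. Switching only the left one of the two common crossings gives a diagram $M$ with two pentagons, and $M$ is invariant under the half turn. By (6) and the last relation in (4),
$$\begin{aligned}
M&=G+\delta^{-1}\big((x^2)^\uparrow\,(Xx^2)^\downarrow-(\hat x^2)^\uparrow\,(Xx^2-\delta x^2)^\downarrow\big)\\
&=Z+(x^2)^\uparrow(x^2)^\downarrow-\{2\}B^\uparrow B^\downarrow .
\end{aligned}$$
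The last two terms are also invariant under the half turn. ∎

## 4. Reduction

Let $W_m\subset I_m$ be the $\mathbb Z[\delta]$-span of the tensors $\langle D\rangle$. It contains the span of the diagrams as normalised in [W], and the two agree once $\delta$ is inverted. Let $F^N\subset W_m$ be spanned by the diagrams with at most $N$ crossings.

Relations (1), (2) and (4) remove every interior face with at most two corners and every triangle which is not a hexagon. By (3) and Lemma 2.2(a), $F^N$ is therefore spanned by $F^{N-1}$ and lensless diagrams. In particular $W_2$ is spanned by $1,U,X,X'$.

To *mark* a square is to replace it by $Y$.

**Lemma 4.1.** A diagram with $N$ crossings in which some squares are marked gives an element of $F^N$.

*Proof.* We use induction on the number of marks. Suppose a marked square has a leg which ends at an unmarked vertex. Then (6) removes the mark. A dot which this places on another $Y$ is removed by the last statement of Proposition 3.1. A closed double loop, and a double edge with two dots, have values in $\mathbb Z[\delta]$. No term has more than $N$ double edges.

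It remains to evaluate a closed component made entirely of marked squares. Cutting an edge expresses its value as the trace of an endomorphism of $T$. Add a vertex at each of the two cut ends. By the case just treated this gives an element of $W_2$. It factors through $T$, so it is a $\mathbb Z[\delta]$-combination of $X'$ and $U$. Hence the endomorphism is such a combination of $A$ and $\bullet^2$, and its trace lies in $\mathbb Z[\delta]$. ∎

For a lensless diagram $D$, let $[D]$ be the tensor obtained by marking every square.

**Proposition 4.2.** If $D$ is non-elliptic with $N$ crossings, then $[D]$ modulo $F^{N-1}$ depends only on the class of $D$. These elements span $F^N/F^{N-1}$.

*Proof.* Write $\equiv$ for congruence modulo $F^{N-1}$. The relations and Lemma 4.1 give three rules.

1. An unmarked square is congruent to $-\delta$ times the marked square.
2. A marked square with a leg ending at an unmarked vertex is congruent to the pentagon obtained by switching that crossing.
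3. A diagram is congruent to $0$ if it contains $L_5$, or a triangle which is not a hexagon and has no side on a marked square.

A hexagon move away from the squares preserves $[D]$. By Lemma 3.2 a slide preserves $[D]$ modulo $F^{N-1}$. This proves the first statement.

Next we show that $[D]\equiv0$ if $D$ is lensless and a triangle shares a side with a square. Colour the faces as a chessboard. Form the graph whose nodes are the faces with the colour of this square and whose edges are the crossings. Identify all nodes which are not squares to a single root. Following a strand to the boundary shows that this graph is connected.

Choose a spanning tree which contains a crossing common to the square and the triangle. Apply rule 2 along the tree, working outwards from the root. This removes all marks of this colour and leaves the triangle with a narrow corner, so rule 3 applies.

Now let $D$ be any lensless diagram. By rule 1, $\langle D\rangle$ is congruent to a multiple of $[D]$. We show that $[D]$ is in the required span by downward induction on the number of squares.

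If $D$ is not non-elliptic, apply moves until we first meet either a triangle next to a square, or a face of size less than six which is not a square. This changes neither $[D]$ modulo $F^{N-1}$ nor the number of squares. If there is now no pentagon, then $[D]\equiv0$ by the above and rule 3. Otherwise switch the wide corner of a pentagon, to get a diagram $D'$ with more squares. Then $[D]\equiv[D']$, or $[D]\equiv-\delta[D']$ if the opposite face has also become a square. ∎

## 5. Dyck paths

In this section we associate to a non-elliptic class a Dyck path and a non-elliptic diagram of rank two. The use of Dyck paths was suggested by the treatment of medial graphs in [GLX].

### 5.1 Standard diagrams

Draw the diagrams in the upper half plane, with boundary points $1,\dots,2m$. The *path* of a graph is the Dyck path $P$, where $P(i)$ is the number of strands with exactly one end in $\{1,\dots,i\}$.

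Let $i$ be the first peak of $P$. In a lensless graph the strands at $i$ and $i+1$ either form a cap or cross. Call the graph *standard* if it is empty, or if the edges at $i$ and $i+1$ form a cap or meet at a crossing and removing this cap or crossing leaves a standard graph. By Lemma 2.2(b), every non-elliptic class contains a diagram whose graph is standard.

Building a standard graph one step at a time shows two things. First, its strands can be drawn running from left to right. So each interior face has one left and one right corner, which we call *lateral*, and its other corners are *top* or *bottom* corners. Second, each interior face has a bottom corner.

A quadrilateral is therefore either *straight*, with one top and one bottom corner, or *bent*, with two bottom corners. Join the two non-lateral corners of each quadrilateral. Each crossing has one face above it and one below, so this divides the crossings into paths, which we call *tracks*. A track passes through at most one bent face.

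A crossing is *upright* if its lateral corners are wide, and *level* otherwise. Let $n(f)$ be the number of corners of an interior face at upright crossings. Let $v(f)$ be its number of wide top or bottom corners. Then
$$|f|-6=n(f)+2v(f)-4.\tag{7}$$

The lateral crossings of a square are level and the other two are upright. A *bead* is a maximal chain of upright crossings joined through squares; it may be a single crossing. A bead lies on a track. In the trivalent graph it has two *ends*, which are its vertices not on squares. The face *ahead* of an end is the face between its two single edges.

The *shadow* $\bar D$ is the four-valent graph obtained by erasing the level double edges and contracting each bead to a point. A face of $\bar D$ is a union of non-square faces of $D$, joined across level crossings. If it is a disc, they are joined in the pattern of a tree.

Suppose the face ahead of an end is a quadrilateral whose other three crossings are level. It is then a pentagon, and switching its wide corner makes it a square. Provided no second square is created, we call this an *extension* of the end. The inverse operation is a *retraction*, and any bead which contains a square can be retracted at either end.

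Extensions and retractions do not change the shadow. If the shadow is lensless the proviso always holds, since a second square would arise only from two beads bounding a lens.

If the side crossed by a slide has one upright and one level crossing, then the slide is a retraction followed by an extension. We call such a slide *mixed*. If both crossings are upright, then the slide deletes one bead and joins two others.

Call a diagram *normal* if it is non-elliptic and standard, and its shadow is lensless and has no triangle.

**Lemma 5.1.** Every non-elliptic class contains a normal diagram.

*Proof.* Take a standard diagram in the class, and use slides to make the number of beads as small as possible. Suppose the result is not normal. By Lemma 2.2(a), its shadow has an interior face $\Phi$ which is a disc with $N\le3$ corners. Use mixed slides to make the number of faces of $D$ in $\Phi$ as small as possible.

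For a face $f$ in $\Phi$, let $s(f)$ count the pairs consisting of a side of $f$ on a square and a lateral corner of $f$ on that side. No face with $s(f)>0$ is a target. Indeed, the slide would either reduce the number of beads or be mixed. A mixed slide would remove $f$ from $\Phi$, and the old square would join a face of the other colour.

The upright crossings of a square divide its boundary into two arcs. Each such arc on the boundary of $\Phi$ merges two corners in the shadow, and contributes two to $\sum s(f)$. Summing (7) over the tree of faces therefore gives
$$N-4=\sum_f\nu(f),\qquad\text{where}\quad \nu(f)=|f|-6-\tfrac12s(f).$$
We show that this sum is non-negative, which is a contradiction.

If $s(f)=0$ then $\nu(f)\ge0$. Suppose $s(f)>0$. By Lemma 2.3, $f$ has $r\ge4$ corners. If $h$ of its lateral corners are wide, then
$$\nu=r+v-6+(h-\tfrac12s),\qquad s\le2h .$$
A side on a square has a wide corner at each end. There are three cases.

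* If $r+v\ge6$ then $\nu\ge0$.
* If $v=0$, the only side on a square joins the two lateral corners. Then $h=s=2$ and $\nu=r-5$. This is non-negative because $f$ is not a target.
* If $r=4$ and $v=1$, then $h=2$ because $f$ is not a target. Then $\nu\ge0$, unless $f$ is bent and both sides away from its narrow corner lie on squares. In that case $\nu=-\frac12$, and we call $f$ *exceptional*.

Call a top corner *charged* if one of its sides lies on a square and leads to a lateral corner, while its other side does not lie on a square. A square with a top corner is straight. It follows that the corner directly below the wide bottom corner of an exceptional face is charged.

Let $f$ in $\Phi$ have a charged corner; it has at most two. If $r+v\ge7$ then $\nu\ge1$. If $r=5$ and $v=1$, there is one charged corner. The adjacent lateral corner then has only one side on a square, so $\nu\ge\frac12$.

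If $r=4$ then $f$ is straight, and $\nu\ge\frac12$ except in one case. In that case the bottom corner is wide, one lateral corner is narrow, and both sides at the other lateral corner lie on squares. Then $\nu=0$, and the corner directly below the bottom corner is again charged.

So we can descend within $\Phi$ from each exceptional face to a charged corner which accounts for a surplus of $\frac12$. Different exceptional faces lead to different corners, since the descent can be retraced uniquely. Hence $\sum\nu(f)\ge0$. ∎

### 5.2 Displacements

Let $D$ be normal, and let $E$ be obtained from $D$ by extensions and retractions. For an end $a$, let $d_a$ be its number of extensions minus its number of retractions. Since tracks are paths, these numbers determine $E$.

An edge of the shadow is a curve of single edges, with level double edges attached on either side. Two such curves meet at $a$. Call the side on which the bead of $a$ lies the *near* side. An extension of $a$ has the following effect.

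* It removes one attachment from the far side of each of the two curves. These are the two ends of the double edge of the pentagon.
* It removes two attachments from the near side, at the lateral corners. If the face is straight, one comes from each curve. If it is bent, both come from the same curve.

Suppose $d_a>0$. Let $\epsilon$ be one of the two curves, and suppose it leads to an end $b$ whose bead lies on the far side. Let $\ell$ be the number of attachments on the near side of $\epsilon$ in $D$. Let $\sigma$ be the number which the first $d_a$ extensions of $a$ along its track remove from this side. Counting these attachments in $E$ gives $\ell-\sigma-d_b\ge0$, that is,
$$d_b\le\ell-\sigma.\tag{8}$$
If all $d_a$ faces are straight then $\sigma=d_a$. Otherwise $\sigma=d_a+1$ for one curve and $\sigma=d_a-1$ for the other.

Call $a$ *free* if, in the face ahead of it, a narrow lateral corner is adjacent to the corner at $a$.

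**Lemma 5.2.** If $d_a>0$ and $a$ is free, then a sequence of mixed slides of $D$ turns the face ahead of $a$ into a square. Each of these slides decreases $\sum_b|d_b|$.

*Proof.* The face $f$ ahead of $a$ is a quadrilateral with two adjacent narrow corners. It is neither a square nor a pentagon, so its other two corners are wide. These are a lateral corner at an upright crossing $z$, and a non-lateral corner at a level crossing $z'$.

Follow the single edges from $a$ around $f$ to an end $b$ at $z$. If $f$ is straight then $\ell=0$ and $\sigma\ge1$. If $f$ is bent then $\ell=1$ and $\sigma\ge2$. So $d_b<0$ by (8).

Let $f_1$ be the face across the side $zz'$. If it is a square, slide it into $f$. This retracts $b$ and extends $a$.

Otherwise the bead of $b$ is the single crossing $z$, and $f_1$ is ahead of its other end $a_1$. Then $d_{a_1}\ge-d_b>0$, and $a_1$ is free because $z'$ is level. Repeat the argument with $a_1$. The faces $f,f_1,\dots$ form a strip between two strands, so we eventually reach a square. Slide it back along the strip. ∎

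**Lemma 5.3.** Every triangle of $E$ is a hexagon.

*Proof.* Consider the first operation which switches a crossing of a triangle $t$. Until then its bottom crossing is level and its lateral crossings are upright. Switching the bottom crossing would make $t$ a face of the shadow with at most three corners, which is impossible.

So the operation is a retraction at a lateral crossing $c$. Just before it, a face $f$ above or below $c$ is a square. By Lemma 2.3, $f$ is not a square in $D$.

The face above $c$ has both lateral crossings of $t$ as bottom corners. An extension across it would have switched one of them, so $f$ is below $c$. The end at $c$ with $f$ ahead of it has positive displacement at this stage. It is free in $D$, because the bottom crossing of $t$ is level. By Lemma 5.2, slides of $D$ make $f$ a square. This contradicts Lemma 2.3. ∎

**Lemma 5.4.** If $E$ is non-elliptic, then it is obtained from $D$ by slides.

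*Proof.* Both diagrams are normal. Apply mixed slides to both so as to minimise $\sum|d_a|$. By Lemma 5.2, no end with $d_a>0$ is free in $D$, and no end with $d_a<0$ is free in $E$.

Suppose $k=\max|d_a|>0$. Exchanging $D$ and $E$ if necessary, take $a$ with $d_a=k$. Since $a$ is not free, each lateral corner adjacent to it in the face ahead is wide. Each of these gives a curve with $\ell=0$ to which (8) applies.

If any of the $k$ faces crossed by $a$ were bent, then one of these curves would have $\sigma=k+1$. This would give $|d_b|>k$. So all $k$ faces are straight. Both curves at $a$ are then single edges in $D$, and both lead to ends $b$ with $d_b=-k$.

The same argument applies to these ends, with $D$ and $E$ exchanged. Continuing, we find a closed curve of single edges in $D$ all of whose vertices are ends. At an end the curve does not reverse its left-right direction. So it cannot close up, which is a contradiction. Hence $k=0$. ∎

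### 5.3 The injection

**Lemma 5.5.** The path of the shadow of a normal diagram lies weakly below the path of the diagram. Two normal diagrams with the same path and the same shadow are related by extensions and retractions.

*Proof.* Retract all beads so that no squares remain.

For the first statement, build the diagram one step at a time. A cap changes both paths in the same way. A crossing added at the gap $i$ changes each path only at $i$, and gives the path of the diagram a peak there. So the inequality is preserved.

For the second statement we use *shifts*. A shift is an extension followed by a retraction of the other end of the bead. It moves the wide corner of a pentagon from one non-lateral corner to the other. By Lemma 5.3, all triangles remain hexagons under any sequence of shifts. This property is inherited when a cap or a crossing is removed from the boundary, and so is the property that the shadow is lensless. We show by induction that two standard diagrams without squares which have these properties, and which have the same path and shadow, are related by shifts.

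Let $\Phi$ be the face of the shadow at the gap given by the first peak. Call $\Phi$ *small* if it meets no other gap and has at most one corner. If the diagram has a cap at this gap, then $\Phi$ is small with no corner. If it has an upright crossing, then $\Phi$ is small with one corner.

Suppose it has a level crossing and yet $\Phi$ is small, with $N\le1$ corners. Then $\Phi$ is a tree consisting of the face at the gap and $k\ge1$ interior faces. By (7), the sum of $|f|-6$ over these interior faces is
$$N+2(2k-1)-4k=N-2<0 .$$
So one of them has $v(f)=1$ and $n(f)\le1$. It has at most four corners and is not a hexagon, so it is a pentagon whose wide corner is not lateral. A shift transfers it to the face of the shadow opposite $\Phi$ at its corner, and so decreases $k$. Repeating this, we make the crossing at the gap upright.

After these shifts, the piece at the gap is determined by the shadow. It is therefore the same in both diagrams. Remove it and apply the inductive hypothesis. ∎

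**Proposition 5.6.** The number of non-elliptic classes with $2m$ boundary points is at most the number of triples $P_3\ge P_2\ge P_1$ of Dyck paths of length $2m$.

*Proof.* Choose a normal diagram in each class, and record its path $P_3$ and its shadow. By Lemmas 5.5 and 5.4, different classes give different records.

By Lemma 2.2(c), the shadow is determined by its pairing, which has no three mutually crossing arcs. By [CDDSY], these pairings correspond to the oscillating tableaux $\emptyset=\lambda^0,\dots,\lambda^{2m}=\emptyset$ with at most two rows, where $|\lambda^i|$ is the number of arcs over the gap $i$. Put
$$P_2(i)=\lambda^i_1+\lambda^i_2,\qquad P_1(i)=\lambda^i_1-\lambda^i_2 .$$
These are Dyck paths which determine the shadow, and $P_1\le P_2$. The path $P_2$ is the path of the shadow, so $P_2\le P_3$ by Lemma 5.5. ∎

## 6. Comparison

**Theorem 6.1.** Choose one diagram $D$ in each non-elliptic class with $2m$ boundary points. Then the tensors $[D]$ are a basis of $W_m$ over $\mathbb Z[\delta]$, and those with at most $N$ crossings are a basis of $F^N$. The unmarked diagrams are a basis of $I_m$ over $\mathbb Q(q)$, both in our normalisation and in that of [W].

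*Proof.* By Proposition 4.2 the tensors $[D]$ span each $F^N$, so they span $I_m$ over $\mathbb Q(q)$. By Proposition 5.6 there are at most $\dim I_m$ of them. Hence they are linearly independent.

Removing the marks, or changing the normalisation, multiplies $[D]$ by $\pm\delta^k$ modulo diagrams with fewer crossings. This gives the last statement. ∎

In particular the map in Proposition 5.6 is a bijection. For example, with six boundary points there are five classes with no crossing, twelve with one, twelve with two, and the class of the hexagon. This gives $30=\dim I_3$. The square first appears with eight points and the slide with ten.

**Corollary 6.2.** Invert $\delta$ and use (5) to eliminate $Y$. Then (1)–(4) and (6) are a complete set of relations between diagrams over $\mathbb Z[\delta^{\pm1}]$. Every diagram reduces to a unique combination of the chosen non-elliptic diagrams, and the reduction never increases the number of crossings.

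*Proof.* A marked diagram is now by definition a combination of unmarked ones. The proof of Proposition 4.2 then uses only these relations, and uniqueness follows from Theorem 6.1. ∎

These relations are preserved by reflection. So the dihedral group acts on $I_m$ by rotating and reflecting diagrams.

## 7. Symmetry

The dihedral group permutes the non-elliptic classes. However, a slide changes $[D]$ by terms with fewer crossings. So we need a canonical position for the squares.

Two slides of a diagram are *independent* if neither switches any of the six crossings of the other. The diagrams obtained from a non-elliptic diagram by slides are the vertices of a finite cube complex $\mathcal K$. It has a cube for each set of pairwise independent slides at a vertex. This is a state complex in the sense of [AG]. Its links are flag complexes, so its universal cover is CAT(0) by [BH, II.5.20].

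**Lemma 7.1.** Let a slide $s$ move a square from $g$ to $f$, across the strand $\alpha$. Let it be followed by a slide $t\ne s^{-1}$ which is not independent of $s^{-1}$. Then one of the following holds.

(a) The slide $t$ moves the same square straight on.

(b) The slide $t$ moves another square towards $\alpha$, across the strand on the opposite side of $g$. This square cannot then move straight on while $f$ is a square.

*Proof.* Let $t$ move a square from $f'$ to $g'$. Suppose $f'=f$. Then $g$ and $g'$ are not on adjacent sides of $f$, since otherwise $s^{-1}$ would make $g'$ a pentagon. This gives (a).

Suppose $f'\ne f$, and that $t$ switches a crossing $z$ of $f$ or $g$. If $z$ were on $f$, then $g'$ would share a side with both $f$ and $f'$, and so would have three wide corners. Hence $z$ is at a narrow corner of $g$, and $f'$ is opposite $g$ at $z$.

The face $g'$ shares a side with $g$ and is narrow at the other end of this side. So $g$ is wide there, and the side leads from $z$ to $f$. This is the position described in (b). The next face beyond $g'$ shares a side with $f$, so it cannot be a target for the square at $g'$ while $f$ is a square.

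This position is symmetric in $s^{-1}$ and $t$. So it also covers the case in which $s^{-1}$ switches one of the six crossings of $t$. ∎

A sequence of slides is *reduced* if it lifts to a shortest edge path in the universal cover of $\mathcal K$.

**Proposition 7.2.** In a reduced sequence, each square always moves straight on. The complex $\mathcal K$ is CAT(0).

*Proof.* The slides of a reduced sequence are partially ordered by the nesting of the corresponding hyperplanes. The linear extensions of this order are the rearrangements of the sequence by commuting independent slides; see [S]. A covering pair can be made consecutive, so it has type (a) or (b).

Take a shortest counterexample. Its first and last slides $s$ and $t$ are successive slides of one square which does not go straight on. By minimality they are first and last in every rearrangement. So there is a chain of coverings $s=s_0<s_1<\dots<s_k=t$. Let $y_i$ be the square moved by $s_i$.

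We claim that all these coverings have type (b). The square $y_0$ does not move between $s$ and $t$, so the first covering has type (b). Suppose that $i<k$, that $s_{i-1}<s_i$ has type (b), and that $y_{i-1}$ does not move again before $t$. By minimality $y_i$ could only move straight on, and $y_{i-1}$ prevents this. So $y_i$ does not move again before $t$, and the next covering has type (b). This proves the claim.

Let $\alpha_i$ be the strand crossed by $s_i$. By Lemma 2.3, consecutive strands are disjoint. By (b), $\alpha_{i-1}$ and $\alpha_{i+1}$ lie on opposite sides of $\alpha_i$. Hence $\alpha_0$ and $\alpha_k$ are disjoint. But they contain equal or adjacent sides of the face where $y_0$ rests. This contradiction proves the first statement.

It follows that reduced sequences have bounded length, so the universal cover is finite. A bounded complete CAT(0) space has a unique circumcentre [BH, II.2.7]. The covering transformations fix this point and act freely, so they are trivial. ∎

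Let $\mathcal C$ be a non-elliptic class, and form $\mathcal K$ from any diagram in it. Take the smallest cube which contains the circumcentre of $\mathcal K$, and any vertex $D$ of this cube. In $D$, replace the square and target of each slide of the cube by $Z$. Mark the remaining squares. Call the resulting tensor $b(\mathcal C)$.

Thus $b(\mathcal C)$ is a single planar diagram in the vertices $x$, $Y$ and $Z$. If no slide is possible, it is $[D]$.

**Theorem 7.3.** The tensor $b(\mathcal C)$ depends only on $\mathcal C$. These tensors are a basis of $W_m$ over $\mathbb Z[\delta]$, and
$$g\cdot b(\mathcal C)=b(g\cdot\mathcal C)$$
for every rotation or reflection $g$.

*Proof.* The configurations of independent slides meet at most in their external edges, so the replacements can be made simultaneously. By Lemma 3.2, the result does not depend on the vertex of the cube.

By Lemma 2.3, a triangle has no crossing in common with a square or a target. So a hexagon move commutes with all slides and induces an isomorphism of the complexes $\mathcal K$. It preserves the tensor by (3). Hence $b(\mathcal C)$ is well defined.

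It differs from $[D]$ by a $\mathbb Z[\delta]$-combination of diagrams with fewer crossings. So these tensors are a basis by Theorem 6.1. The construction uses neither a base point nor an orientation, and $Y$ and $Z$ have the symmetries of the configurations they replace. This gives the last statement. ∎

If we invert $\{2\}=\delta^2-2$, the vertex $Z$ can be avoided and both moves become identities. Since $\mathcal K$ is simply connected, each square can be followed unambiguously through it. Any two edges of $\mathcal K$ are parallel or lie on a common reduced sequence. So by Proposition 7.2, a square which can move does so along only one axis.

Replace each such square by $Y+\{2\}^{-1}\hat A\hat A$, where one arc joins the two front legs and the other joins the two back legs. Replace the other squares by $Y$.

**Corollary 7.4.** With this rule, all diagrams in a non-elliptic class have the same tensor. These tensors are a basis over $\mathbb Z[\delta,(\delta^2-2)^{-1}]$, and are permuted by the dihedral group.

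*Proof.* By the last relation in (4), the tensor $G$ is replaced by
$$G+\{2\}^{-1}\hat A^\uparrow(\hat A^\downarrow-\{2\}B^\downarrow)=Z-B^\uparrow\hat A^\downarrow-\hat A^\uparrow B^\downarrow+\{2\}^{-1}\hat A^\uparrow\hat A^\downarrow .$$
This is invariant under the half turn, so the slide is an identity. The rest follows as in Theorem 7.3. ∎

## 8. Fundamental representations

The fundamental representations are $S$, $\Lambda^1$ and $\Lambda^2$. Given a tensor product of these, represent each factor $S$ by a boundary point. Represent each other factor $\Lambda^{c_j}$ by two adjacent points, and call the gap between them the $j$-th gap.

The *width* of a gap is the size of the face at that gap, provided this face meets no other gap. Otherwise the width is infinite. Width $0$ is a cap and width $1$ is $x$. Width $2$ is either $X$ or $x^2$; these correspond to the two cut paths of weight $(0,1,0)$ in [W, §4]. Both moves preserve widths which are at most two.

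**Theorem 8.1.** Take the non-elliptic classes $\mathcal C$ in which the $j$-th gap has width $c_j$ for every $j$. Project $b(\mathcal C)$ onto $\Lambda^{c_j}$ at each of these gaps. The resulting tensors are a basis over $\mathbb Q(q)$ of the invariants of the given tensor product. These bases are carried to one another by rotations and reflections.

*Proof.* For a sequence $c$ with entries in $\{0,1,2\}$, let $I(c)\subset I_m$ consist of the tensors which lie in $\bigoplus_{k\le c_j}\Lambda^k$ at the $j$-th gap for each $j$. By the table of eigenvalues, $I(c)$ is the image of a product of the operators $U$, $X'$ and $X$. So it is spanned by diagrams whose widths are at most $c$. Conversely, every such diagram lies in $I(c)$, and so does $b(\mathcal C)$ for every class with these widths.

Over $\mathbb Q(q)$ we can reduce an unmarked diagram as follows. Apply moves until a face of size less than six other than a square appears, and then apply the relation for that face. Each resulting term has fewer crossings, or the same number of crossings and more squares. A hexagon move destroys a square only by creating a triangle which is then removed.

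No step increases a width which is at most two. A double leg of a relation is either kept or erased, and neither increases such a width. Apart from the legs, a region of size at most two occurs outside the face of a relation only in (1), (2), (3) and the relations for $Xx^k$. In each of these, that region has size at most two in every term on the right.

So $I(c)$ is spanned by non-elliptic diagrams of widths at most $c$. Applying the same reduction to the lower terms of a slide shows that one diagram from each class suffices. By Theorem 7.3 the corresponding tensors $b(\mathcal C)$ are linearly independent, so they are a basis of $I(c)$.

The projection identifies the required space of invariants with $I(c)/\sum_{c'<c}I(c')$. The classes whose widths are exactly $c$ therefore give a basis. The projections are compatible with rotation and reflection, so the last statement follows from Theorem 7.3. ∎
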